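\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Central limit theorems, analyticity, and algorithms for the random
cluster model on bounded-degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $\Delta\ge3$ and a real $q>2$, and let $\beta_c$ be the order--disorder
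threshold of the random cluster model on random $\Delta$-regular graphs. We
prove that for $\beta<\beta_c$ the number of occupied edges obeys a central
limit theorem on \emph{every} growing sequence of graphs of maximum degree
$\Delta$, and that this statement is false immediately above $\beta_c$.
Below $\beta_c$ we also obtain local convergence to the free measure and a
twice differentiable free energy along all locally convergent sequences.
The corresponding results of Helmuth, Jenssen, and Perkins assume that $q$
is large and that the graphs are locally tree-like regular expanders.

In the same range of $\beta$ we prove exponential decay of correlations and
analyticity, and give a deterministic approximate counting algorithm, for
classes of graphs that include all finite vertex-transitive graphs and
random regular graphs. The proofs rest on a comparison with an
integer-valued height function.
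\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite graph, let $q,\beta>0$, and put $w=e^\beta-1$. The
random cluster measure on subsets of $E$ is
\[
 \mu_G(A)=\frac{q^{c(A)}w^{|A|}}{Z_G(q,w)},\qquad
 Z_G(q,w)=\sum_{A\subseteq E}q^{c(A)}w^{|A|},
\]
where $c(A)$ counts the components, or \emph{clusters}, of $(V,A)$. When $q$
is an integer, $Z_G$ is the partition function of the ferromagnetic Potts
model. We write $\mathbf A$ for a sample from $\mu_G$ and $C_v$ for the
cluster of $v$.

Helmuth, Jenssen, and Perkins \cite[Theorem~1]{HJP} described both phases of
this model on locally tree-like $\Delta$-regular small-set expanders, for
$\Delta\ge5$ and $q\ge\Delta^{\Omega(\Delta)}$. Off criticality they proved
analyticity of the free energy, local convergence, exponential decay of
correlations, and a central limit theorem for $|\mathbf A|$. They asked for
an extension to all $q>2$. On locally tree-like regular graphs the critical
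point is now known \cite{GSVY,BBC} to be
\begin{equation}\label{eq:bc}
 \beta_c=\beta_c(q,\Delta)=\log\frac{q-2}{(q-1)^{1-2/\Delta}-1}.
\end{equation}

We study the disordered phase $\beta<\beta_c$ for all $q>2$ and
$\Delta\ge3$. Our main finding is that the central limit theorem and local
convergence need no assumption on the graph other than the degree bound.

Tree recursions are unavailable at this generality, and there is no small
parameter in which to expand. We start instead from an observation of Bencs,
Borb\'enyi, and Csikv\'ari \cite{BBC}. If $q-1$ of the colors are lumped
together, the Potts model becomes an Ising model whose field changes sign at
$\beta_c$. We use this in reverse: we replace one color by $q-1$ new colors,
replace one of those in the same way, and continue indefinitely. Doing so
for two of the original colors produces a height function with values in
$\Z$. Its sign clusters dominate the random cluster model, and its potential
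is confining when $\beta<\beta_c$. A Fourier argument then bounds its
fluctuations on any graph.

\subsection{The disordered phase on bounded-degree graphs}

Throughout, $\Delta\ge3$ and $q>2$ are fixed, $w_c=e^{\beta_c}-1$, and
$\cG_\Delta$ is the class of finite graphs of maximum degree at most
$\Delta$. Let $B_R(v)$ be the subgraph induced by the ball of radius $R$
about $v$. A sequence of graphs \emph{converges locally} if, for each $R$,
the law of the rooted graph $B_R(v)$ at a uniform vertex $v$ converges. We
write $\Cov(e,f)$ for the covariance of the indicators of $e\in\mathbf A$
and $f\in\mathbf A$. It is non-negative by the FKG inequality.

\subsubsection{Main probabilistic results}

\begin{theorem}\label{thm:main}
Let $0<\beta<\beta_c$. There are $K,\alpha>0$, depending only on
$q,\Delta,\beta$, such that the following hold for every $G\in\cG_\Delta$
with $n$ vertices.
\begin{enumerate}
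\item $\sum_v\E|C_v|\le Kn$. For $\eps>0$, the probability that some cluster
has at least $\eps n$ vertices is at most $qe^{-\eps^2n/K}$.
\item For $R>T\ge1$, the total variation distance between the restrictions
of $\mu_G$ and $\mu_{B_R(v)}$ to $B_T(v)$, averaged over $v$, is at most
$K\Delta^{T+1}/(R-T)$.
\item For $R\ge1$, $\sum_{e,f:\,\dist(e,f)\ge R}\Cov(e,f)\le KnR^{-\alpha}$.
\item $|E|/K\le\Var|\mathbf A|\le K|E|$.
\end{enumerate}
Moreover, for every sequence $G_n\in\cG_\Delta$ with $|E(G_n)|\to\infty$:
\begin{enumerate}\setcounter{enumi}{4}
\item $(|\mathbf A|-\E|\mathbf A|)/\sqrt{\Var|\mathbf A|}$ converges in
distribution to a standard Gaussian.
\item If $G_n$ converges locally, then $|V(G_n)|^{-1}\log Z_{G_n}$ converges
on $(0,\beta_c)$ to a $C^2$ function of $\beta$, and its first two
derivatives converge too. If the $G_n$ are $\Delta$-regular and locally
tree-like, the limit is $\log q+\frac\Delta2\log(1+w/q)$ and
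$\Var|\mathbf A|\sim|E(G_n)|\,qw/(q+w)^2$.
\end{enumerate}
\end{theorem}

By part (2), along a locally convergent sequence the measures converge
locally to the free random cluster measure of the limiting graph. The
threshold in Theorem~\ref{thm:main} is optimal for every $q$ and $\Delta$.

\begin{theorem}\label{thm:sharp}
There is $\beta^*>\beta_c$ such that for each $\beta\in(\beta_c,\beta^*)$
there are graphs $G_n\in\cG_\Delta$ with $|E(G_n)|\to\infty$ on which
$\Var|\mathbf A|=\Theta(|E(G_n)|^2)$ and the central limit theorem fails.
\end{theorem}

Exponential decay and analyticity call for control at every vertex. We show
that a first moment bound is enough, whatever the volume growth of the
graph. Put $\chi(G,\beta)=\max_v\E|C_v|$.

\begin{theorem}\label{thm:analytic}
Let $0<\beta<\beta'$ and $\chi<\infty$. There are $M,\lambda>0$ and a
complex neighborhood $\mathcal U$ of $[0,e^\beta-1]$ such that every
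$G\in\cG_\Delta$ with $\chi(G,\beta')\le\chi$ has the following properties
at inverse temperature $\beta$.
\begin{enumerate}
\item $\E e^{\lambda|C_v|}\le M$ for all $v\in V$.
\item $\Cov(e,f)\le Me^{-\lambda\dist(e,f)}$ for all $e,f\in E$.
\item $Z_G(q,z)\ne0$ for all $z\in\mathcal U$.
\end{enumerate}
Any pointwise limit of $|V(G)|^{-1}\log Z_G$ along such graphs is analytic
on $(0,\beta')$.
\end{theorem}

We verify the hypothesis up to $\beta_c$ for two families. Call $G$
\emph{$\kappa$-homogeneous} if for each vertex $v$ there is
$H\in\cG_\Delta$ in which at least a $\kappa$-fraction of the vertices are
images of $v$ under embeddings of $G$ as a subgraph of $H$. Any subgraph of
a finite vertex-transitive graph of degree at most $\Delta$ is
$1$-homogeneous. Any finite subgraph of an amenable transitive graph of
degree at most $\Delta$ is $\frac12$-homogeneous, as $H$ may be induced by a
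F{\o}lner set.

Call $G$ \emph{$(\eps,\kappa)$-sparse} if every set $S$ of at most
$\kappa|V|$ vertices spans at most $(1+\eps)|S|$ edges. For each $\eps>0$
there is $\kappa>0$ for which the random $\Delta$-regular graph has this
property with high probability \cite[Theorem~4.16]{HLW}.

\begin{theorem}\label{thm:classes}
There is $\eps_0=\eps_0(q,\Delta)>0$ with the following property. For all
$\beta'<\beta_c$ and $\kappa>0$ there is $\chi<\infty$ such that
$\chi(G,\beta')\le\chi$ whenever $G\in\cG_\Delta$ is $\kappa$-homogeneous or
$(\eps_0,\kappa)$-sparse. An arbitrary $G\in\cG_\Delta$ satisfies the same
bound after the deletion of at most $\kappa|V|$ suitable vertices.
\end{theorem}

\subsubsection{Related literature}

On locally tree-like regular graphs the free energy was found for all
$q\ge2$ in \cite{BBC}. Local limits were studied in \cite{BDS,DZ}. Bencs and
Borb\'enyi \cite{BB} recently determined them for all real $q>2$, together
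with the size of the largest cluster on expanders. These results are laws of
large numbers and large deviation bounds, and they use tree-likeness. We
know of no earlier central limit theorem reaching $\beta_c$ for all $q>2$,
even on random regular graphs.

On $\Z^d$, subcritical analyticity is due to Ott \cite{Ott}; see also
\cite{DG}. Theorem~\ref{thm:analytic}(3) is an analogue that allows
exponential volume growth. Part (1) of that theorem is a variant of an
argument of Hutchcroft \cite{Hut}, which builds on \cite{DRT}.

\subsection{Approximate counting and sampling}

An FPTAS is a deterministic algorithm that computes $Z_G$ to within a factor
$e^{\pm\eps}$ in time polynomial in $|V|$ and $1/\eps$. An efficient sampler
achieves total variation error $\eps$ within the same kind of time bound.

\begin{theorem}\label{thm:alg}
Let $0<\beta<\beta_c$ and $\kappa>0$, with $q$ and $w$ rational. There are
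an FPTAS and an efficient sampler for the random cluster model on the graphs
in $\cG_\Delta$ that are $\kappa$-homogeneous or $(\eps_0,\kappa)$-sparse.
\end{theorem}

For integer $q$, approximate counting on $\cG_\Delta$ is \#BIS-hard when
$\beta>\beta_c$ \cite{GSVY}. For $q$ large in terms of $\Delta$, the
algorithms of \cite{HJP} work at all temperatures on small-set expanders,
and \cite{Carlson} treats weaker expanders away from $\beta_c$. On random
regular graphs, Galanis and \v{S}tefankovi\v{c} \cite{GS} give fast
randomized samplers for all $q>2$ and all $\beta$. The counting algorithm
here is deterministic, and it applies to graphs with many short cycles, such
as arbitrary Cayley graphs.

\subsection{Open problems}

We do not treat the ordered phase. In the disordered phase we fall short of
exponential decay, analyticity, and an FPTAS on all of $\cG_\Delta$. In
particular, Theorem~\ref{thm:classes} does not cover every expander
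considered in \cite{HJP}. Our proofs reduce all three properties to the
following statement.

\begin{conj}
If $\beta<\beta_c$, then $\sup_{G\in\cG_\Delta}\chi(G,\beta)<\infty$.
\end{conj}

This asks for a bound on the row sums of the matrix of connection
probabilities. Corollary~\ref{cor:l2} bounds only its largest eigenvalue.

\subsection{Organization of the paper}

Section~\ref{sec:height} develops the comparison with a height function.
Theorems~\ref{thm:main} and~\ref{thm:sharp} are proved in
Sections~\ref{sec:clt} and~\ref{sec:sharp}. Section~\ref{sec:analytic}
contains the proofs of Theorems~\ref{thm:analytic} and~\ref{thm:classes},
and Section~\ref{sec:alg} gives the algorithms.

We use the following standard facts \cite[Chapter~3]{Grimmett} freely.
Conditioned on the states of any set of edges, $\mu_G$ satisfies the FKG
inequality and is stochastically increasing in those states. It is also
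increasing in $w$ and in $G$. The conditional probability that an edge is
occupied lies in $[w/(q+w),w/(1+w)]$. Conditioning an edge to be unoccupied
is the same as deleting it.

\section{Height function representation and estimates}\label{sec:height}

In this section $0<w<w_c$ is fixed, and $Z_F(s)$ stands for $Z_F(s,w)$. Set
\[
 b=q-1,\qquad \rho=\frac{1+w}{1+w/b}>1,\qquad
 h=\log b-\frac\Delta2\log\rho .
\]
The quantity $\rho$ increases with $w$, and by \eqref{eq:bc} it equals
$b^{2/\Delta}$ at $w_c$. Hence $h>0$. For $a\in\R^V$ write
$a(C)=\sum_{v\in C}a_v$. Our goal is the following estimate.

\begin{prop}\label{prop:gauss}
There is $K_0=K_0(h)$ such that for all $G\in\cG_\Delta$ and
$a\in[0,\infty)^V$,
\[
 \E\prod_{C}\Big(1-\frac2q+\frac2q\cosh a(C)\Big)\le
 \exp\big(K_0\|a\|_2^2\big),
\]
where the product is over the clusters of $\mathbf A$.
\end{prop}

\subsection{Admissible cluster weights}

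Call a function $W\colon\cG_\Delta\to[1,\infty)$ \emph{admissible} if it is
multiplicative over components, equals $1$ on a single vertex, and never
decreases when an edge is added. Let $r(F)$ be the cycle rank of $F$, so
that $r(V,A)=|A|-|V|+c(A)$. Let $F_x$ be obtained from $F$ by keeping each
edge independently with probability $x$.

\begin{lemma}\label{lem:adm}
If $W$ is admissible and $x\in[0,1]$, then so are $b^{r}W$,
\[
 T_xW(F)=\E\,W(F_x),\qquad\text{and}\qquad
 M_xW(F)=\prod_{C\text{ component of }F}\big(1-x+xW(C)\big).
\]
\end{lemma}

\begin{proof}
The only point to check is that $M_xW$ does not decrease when an edge joins
two components. If they have weights $W_1,W_2$, the merged component has
weight at least $W_1W_2$, and
\begin{equation}\label{eq:merge}
 1-x+xW_1W_2-(1-x+xW_1)(1-x+xW_2)=x(1-x)(W_1-1)(W_2-1).
\end{equation}
The right side is non-negative.
\end{proof}

\subsection{The height model}

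For $F=(V,E)\in\cG_\Delta$ and $k\in\Z^V$, let $F^k$ be the spanning
subgraph formed by the edges $uv$ with $k_u=k_v$. Give $k$ the weight
\[
 m_F(k)=Z_{F^k}(q-2)\prod_{v\in V}b^{-|k_v|}
 \prod_{uv\in E}\rho^{(|k_u|+|k_v|-|k_u-k_v|)/2}.
\]
The exponent of $\rho$ is $\min(|k_u|,|k_v|)$ when $k_uk_v>0$, and is zero
otherwise. Put $h_v=\log b-\frac12\deg(v)\log\rho\ge h$. Expanding
$Z_{F^k}$ gives
\begin{equation}\label{eq:sos}
 m_F(k)=\sum_{A\subseteq E}(q-2)^{c(A)}w^{|A|}\prod_v e^{-h_v|k_v|}
 \prod_{uv\in A}\one_{k_u=k_v}\prod_{uv\in E\setminus A}\rho^{-|k_u-k_v|/2}.
\end{equation}
In particular $m_F$ is summable. Let $X(F)$ be the sum of $m_F(k)$ over
those $k$ with $k_v\ge1$ for all $v$, with $X=1$ on the graph with no
vertices. For admissible $W$, let $X_W(F)=\sum_{A\subseteq E}w^{|A|}W(V,A)$.

\begin{lemma}\label{lem:X}
There is an admissible $W$ with $X=X_W$.
\end{lemma}

\begin{proof}
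Let $\gamma_F=b^{-|V|}\rho^{|E|}\le e^{-h|V|}$. If $k\ge1$ then
$m_F(k)=\gamma_Fm_F(k-1)$. Summing according to the set $S$ on which
$k-1\ge1$, we obtain
\begin{equation}\label{eq:rec}
 X(F)=\gamma_F\sum_{S\subseteq V}Z_{F-S}(q-2)\,X(F[S]).
\end{equation}
Now let $W$ be any admissible function, and put $U=b^rM_{1/b}W$. If $X$ is
replaced by $X_W$, the right side of \eqref{eq:rec} becomes
\begin{align*}
 \gamma_F\sum_Aw^{|A|}\prod_C\big(q-2+W(C)\big)
 &=\rho^{|E|}\sum_A(w/b)^{|A|}U(V,A)\\
 &=(1+w)^{|E|}\,T_{w/(b+w)}U(F)=X_{W'}(F),
\end{align*}
where $W'=T_{(1+w)/(b+w)}U$. The last step uses
$X_{W'}(F)=(1+w)^{|E|}T_{w/(1+w)}W'(F)$ and $T_xT_y=T_{xy}$. By
Lemma~\ref{lem:adm}, $W'$ is admissible.

Define $W_0=1$ and $W_{j+1}=W_j'$. Then $X_{W_{j+1}}(F)$ equals
$\gamma_FX_{W_j}(F)$ plus terms involving only graphs with fewer vertices.
Since $\gamma_F<1$, induction on $|V|$ and \eqref{eq:rec} give
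$X_{W_j}(F)\to X(F)$. By M\"obius inversion,
$w^{|E|}W_j(F)=\sum_A(-1)^{|E\setminus A|}X_{W_j}(V,A)$. So $W_j$ converges
pointwise. Its limit $W$ is admissible and satisfies $X_W=X$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gauss}}

Let $N(a)=\sum_{k\in\Z^V}m_G(k)\exp(\sum_va_v\sgn k_v)$. We bound
$N(a)/N(0)$ from below by the left side of the proposition, and from above
by its right side.

\emph{Lower bound.} Let $S_+,S_-,S_0$ be the sets where $k$ is positive,
negative, and zero. Given these sets, the total weight is
$X(G[S_+])X(G[S_-])Z_{G[S_0]}(q-2)$. Lemma~\ref{lem:X} therefore yields
\[
 N(a)=\sum_Aw^{|A|}\prod_C\big(q-2+2W(C)\cosh a(C)\big).
\]
Since $W(C)\ge1$, we have $2W(C)/(q-2+2W(C))\ge2/q$, and so
\[
 q-2+2W(C)\cosh a(C)\ge\big(q-2+2W(C)\big)
 \Big(1-\frac2q+\frac2q\cosh a(C)\Big).
\]
Let $\Phi(A)$ be the product in the proposition, and let
$\Psi(A)=M_{2/q}W(V,A)$. We have shown that
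$N(a)/N(0)\ge\E[\Psi\Phi]/\E\Psi$. The function $\Psi$ is increasing by
Lemma~\ref{lem:adm}. So is $\Phi$, by \eqref{eq:merge} and the inequality
$\cosh(x+y)\ge\cosh x\cosh y$ for $x,y\ge0$. The FKG inequality gives
$N(a)/N(0)\ge\E\Phi$.

\emph{Upper bound.} We use positivity in Fourier space, the mechanism behind
Gaussian domination for integer-valued fields \cite{FP}. For $s>0$ let
\[
 P_s(\theta)=\sum_{j\in\Z}e^{-s|j|+ij\theta}
 =\frac{\sinh s}{\cosh s-\cos\theta},\qquad
 P_{s,x}(\theta)=\sum_{j\in\Z}e^{-s|j|+x\sgn j+ij\theta}.
\]
Summing the geometric series,
\[
 \frac{P_{s,x}(\theta)}{P_s(\theta)}
 =1+(\cosh x-1)\Big(1-\frac1{P_s(\theta)}\Big)
 +i\,\frac{\sinh x\,\sin\theta}{\sinh s}.
\]
For $s\ge h$, both $|1-1/P_s|$ and $1/\sinh s$ are at most $L=\coth(h/2)$.
The squared modulus of the ratio is thus at most
$(1+L(\cosh x-1))^2+L^2\sinh^2x$. This is $1+O(x^2)$ near zero and
$O(e^{2|x|})$ everywhere. Hence for some $K_0=K_0(h)$,
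\begin{equation}\label{eq:poisson}
 |P_{s,x}(\theta)|\le e^{K_0x^2}P_s(\theta)\qquad(s\ge h,\ x,\theta\in\R).
\end{equation}

Fix $A$ in \eqref{eq:sos} and orient the edges. The factor attached to
$e=uv$ has the form $\int e^{i(k_u-k_v)\theta_e}\pi_e(d\theta_e)$ for a
probability measure $\pi_e$ on the circle. This measure is uniform if
$e\in A$, and has density $P_{(\log\rho)/2}$ with respect to the uniform
measure otherwise. Let $\vartheta_v$ be the signed sum of the $\theta_e$ at
$v$. Summing over $k$, which is justified by absolute convergence, gives
\[
 N(a)=\sum_A(q-2)^{c(A)}w^{|A|}
 \int\prod_vP_{h_v,a_v}(\vartheta_v)\prod_e\pi_e(d\theta_e).
\]
Now \eqref{eq:poisson} gives $N(a)\le e^{K_0\|a\|_2^2}N(0)$. \qed

\subsection{Consequences for cluster sizes}

Let $\tau(u,v)=\mu_G(u\lra v)$ be the probability that $u$ and $v$ lie in
the same cluster.

\begin{cor}\label{cor:l2}
Let $G\in\cG_\Delta$ have $n$ vertices, and put $K_1=qK_0$. The matrix
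$\tau$ has operator norm at most $K_1$. In particular
$\sum_{u,v}\tau(u,v)\le K_1n$, and $\sum_v\tau(u,v)^2\le K_1^2$ for each
$u$. Moreover, for $s>0$,
\[
 \mu_G\big(\max_v|C_v|\ge s\big)\le q\exp\big(-s^2/(4K_0n)\big).
\]
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:gauss} to $xa$ and compare the terms of order
$x^2$ as $x\downarrow0$. This gives
$\sum_{u,v}a_ua_v\tau(u,v)=\E\sum_Ca(C)^2\le qK_0\|a\|_2^2$ for $a\ge0$. As
$\tau$ is symmetric with non-negative entries, the norm bound follows.

Next take $a_v=x$ for all $v$. Each factor of $\Phi$ is at least $1$ and at
least $e^{x|C|}/q$. So the last probability is at most $qe^{K_0x^2n-xs}$,
and we choose $x=s/(2K_0n)$.
\end{proof}

\section{Fluctuations on bounded-degree graphs}\label{sec:clt}

We parametrize by $t=\log w$ and write $\mu_t,\tau_t,\Cov_t$. Let $\omega_e$
be the indicator of $e\in\mathbf A$. For any event $B$,
\begin{equation}\label{eq:russo}
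 \frac d{dt}\mu_t(B)=\sum_e\Cov_t(\one_B,\omega_e).
\end{equation}

\subsection{Two consequences of monotonicity}

The first is the usual exploration coupling. For $F\subseteq E$, let $V(F)$
be the set of endpoints of edges of $F$.

\begin{lemma}\label{lem:couple}
Let $\xi'\subseteq\xi\subseteq F\subseteq E$. The measures
$\mu_G(\cdot\mid\mathbf A\cap F=\xi)$ and
$\mu_G(\cdot\mid\mathbf A\cap F=\xi')$ have a coupling $(A,A')$ such that
$A'\subseteq A$ and every edge of $A\setminus A'$ lies in a cluster of $A$
that meets $V(F)$.
\end{lemma}

\begin{proof}
Reveal the edges outside $F$ one at a time. Always choose an edge with an
endpoint that is in $V(F)$ or is joined to $V(F)$ by revealed edges of $A$.
Use one uniform variable for both configurations, so that monotonicity keeps
$A'\subseteq A$. When the process stops, let $D$ be the set of vertices
reached. All edges leaving $D$ are unoccupied in both configurations. Both
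conditional laws on $G-D$ are then $\mu_{G-D}$, and we use a common sample.
\end{proof}

Apply the lemma to a single edge $e=xy$. If the event $B$ depends only on
the edges in a set $F'$, we obtain
\begin{equation}\label{eq:cov}
 |\Cov(\one_B,\omega_e)|
 \le\mu_G(\omega_e=1)\,\big|\mu_G(B\mid\omega_e=1)-\mu_G(B\mid\omega_e=0)\big|
 \le\mu_G\big(x\lra V(F')\big).
\end{equation}

The second lemma is a random cluster version of a classical percolation
inequality \cite[Theorem~2.38]{Perc}.

\begin{lemma}\label{lem:power}
For $t_1<t_2$ there is $\gamma=\gamma(q,t_1,t_2)>0$ such that
$\mu_{t_1}(B)\le\mu_{t_2}(B)^{1+\gamma}$ for every graph and every
increasing event $B$.
\end{lemma}

\begin{proof}
Assume $B\neq\emptyset$. Let $t\in[t_1,t_2]$, $\mu=\mu_t$, and
$\nu=\mu(\cdot\mid B)$. Order the edges. Let $p_e$ and $p'_e$ be the
conditional probabilities, under $\mu$ and $\nu$, that $e$ is occupied given
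the earlier edges. Then $p'_e\ge p_e$ by FKG, and $p_e(1-p_e)\ge c_0$ for
some $c_0=c_0(q,t_1,t_2)>0$. Use the chain rule for relative entropy, and
bound each term by the corresponding $\chi^2$-divergence:
\[
 \log\frac1{\mu(B)}\le\sum_e\E_\nu\frac{(p'_e-p_e)^2}{p_e(1-p_e)}
 \le\frac1{c_0}\sum_e\E_\nu[p'_e-p_e].
\]
Since $p_e$ is an increasing function, FKG gives
$\E_\nu p_e\ge\E_\mu p_e=\E_\mu\omega_e$. The last sum is therefore at most
$\sum_e(\E_\nu\omega_e-\E_\mu\omega_e)$, which is
$\frac d{dt}\log\mu_t(B)$ by \eqref{eq:russo}. Integrating proves the lemma
with $1+\gamma=e^{c_0(t_2-t_1)}$.
\end{proof}

\subsection{Continuity of the variance}

Let $\mathcal V(t)=\Var_t|\mathbf A|=\sum_{e,f}\Cov_t(e,f)$. This is the
second derivative of $\log Z_G$ in $t$. The central limit theorem will
follow from a modulus of continuity for $\mathcal V/n$ that does not depend
on the graph.

\begin{prop}\label{prop:holder}
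Let $J=[t_0,t_1]$ with $t_1<\log w_c$. There is $\alpha>0$ such that,
uniformly over $n$-vertex graphs in $\cG_\Delta$, over $t,t'\in J$, and over
$R\ge1$,
\[
 \mathcal V(t)=O(n),\qquad
 |\mathcal V(t)-\mathcal V(t')|=O(n|t-t'|^\alpha),\qquad
 \sum_{\dist(e,f)\ge R}\Cov_t(e,f)=O(nR^{-\alpha}).
\]
\end{prop}

\begin{proof}
Fix $t_2\in(t_1,\log w_c)$, and define
\[
 \sigma(e,f)=\sum_{x\in e,\,z\in f}\tau_{t_2}(x,z),\qquad
 s(e)=\sum_f\sigma(e,f).
\]
Corollary~\ref{cor:l2} gives $\sum_es(e)=O(n)$, and
$\sum_f\sigma(e,f)^2=O(1)$ for each $e$. By \eqref{eq:cov} and
Lemma~\ref{lem:power},
\[
 0\le\Cov_t(e,f)\le\sum_{x\in e,\,z\in f}\tau_{t_1}(x,z)
 \le\sigma(e,f)^{1+\gamma}\qquad(t\in J).
\]
As $\sigma\le4$, this proves the first estimate.

Given $\eta>0$, call a pair $(e,f)$ \emph{heavy} if $\sigma(e,f)\ge\eta$.
The other pairs contribute $O(n\eta^\gamma)$ to $\mathcal V(t)$ for each
$t\in J$. Every edge belongs to $O(\eta^{-2})$ heavy pairs.

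If $B$ depends only on $e$ and $f$, then \eqref{eq:russo} and \eqref{eq:cov}
give $|\frac d{dt}\mu_t(B)|\le s(e)+s(f)$. Hence
$|\frac d{dt}\Cov_t(e,f)|\le3(s(e)+s(f))$. The sum of this bound over heavy
pairs is $O(n\eta^{-2})$, so
\[
 |\mathcal V(t)-\mathcal V(t')|=O\big(n\eta^\gamma+n\eta^{-2}|t-t'|\big).
\]
If $\dist(e,f)\ge R$ and $x\in e$, then \eqref{eq:cov} and Markov's
inequality give $\Cov_t(e,f)\le\E_{t_2}|C_x|/R$. The heavy pairs at distance
at least $R$ thus contribute $O(n\eta^{-2}/R)$. Optimizing $\eta$ proves
both remaining estimates with $\alpha=\gamma/(2+\gamma)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Part (1) is contained in Corollary~\ref{cor:l2}, and part (3) in
Proposition~\ref{prop:holder}.

For part (2), apply Lemma~\ref{lem:couple} with $F$ the set of edges outside
$B_R(v)$, with $\xi$ sampled from $\mu_G$, and with $\xi'=\emptyset$. The
two configurations agree on $B_T(v)$ unless some $u\in B_T(v)$ has
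$|C_u|\ge R-T$. So the distance in question is at most
$\sum_{u\in B_T(v)}\E|C_u|/(R-T)$. Average over $v$ and use part (1).

For parts (4) and (5) we may discard isolated vertices, so that
$n\le2|E|$. The upper bound in (4) is then in
Proposition~\ref{prop:holder}. The lower bound holds because
$\mathcal V(t)\ge\sum_e\Var\omega_e$. Fix $x\in\R$ and put
$s=x/\sqrt{\mathcal V(t)}$, which tends to zero. By Taylor's theorem, for
some $\theta\in[0,1]$,
\[
 \log\E\,e^{s(|\mathbf A|-\E|\mathbf A|)}
 =\frac{x^2}2\cdot\frac{\mathcal V(t+\theta s)}{\mathcal V(t)}
 =\frac{x^2}2\big(1+O(|s|^\alpha)\big).
\]
Convergence of moment generating functions proves (5).

For part (6), let $\varphi_n(t)=|V(G_n)|^{-1}\log Z_{G_n}$. Then
$\varphi_n'(t)$ is the average over $v$ of
$\frac12\sum_{e\ni v}\E\omega_e$. By part (2), it is within $O(1/R)$ of the
average of a bounded function of the rooted graph $B_R(v)$. So
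$\varphi_n'(t)$ converges. Since $0\le\varphi_n'(t)\le\Delta e^t$ and
$\varphi_n(-\infty)=\log q$, the functions $\varphi_n$ converge as well.

By Proposition~\ref{prop:holder}, the $\varphi_n''$ are bounded and
equicontinuous on compact intervals. The Arzel\`a--Ascoli theorem shows that
they converge locally uniformly to the second derivative of the limit.
Finally, on a finite tree the edges are occupied independently with
probability $w/(q+w)$. In the regular tree-like case this gives
$\varphi_n'\to\frac\Delta2\cdot\frac w{q+w}$, and both formulas follow. \qed

\section{Failure of the central limit theorem above $\beta_c$}
\label{sec:sharp}

Let $H_n$ be a locally tree-like sequence of $\Delta$-regular graphs with
edge expansion bounded away from zero; random regular graphs provide one.
Write $m=|E(H_n)|$. We use the following consequence of
\cite[Theorem~1.1]{BB}. For fixed $w$ and $\eps>0$, with probability
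$1-e^{-\Omega(m)}$, the density $|\mathbf A|/m$ is within $\eps$ of the edge
marginal of the free tree measure if $w<w_c$, of the wired tree measure if
$w>w_c$, and of one of the two if $w=w_c$.

At $w_c$ these two measures are stochastically ordered and distinct
\cite[Section~1]{BB}. Their edge marginals therefore satisfy
$p_{\rm f}<p_{\rm w}$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $I$ be the middle third of $[p_{\rm f},p_{\rm w}]$, and let $B$ be the
event that $|\mathbf A|/m$ lies below $I$. Take $\eta>0$ small and
$w_c<w<(1+\eta)w_c$. Call a spanning subgraph $G$ of $H_n$ \emph{close} if
it omits at most $2\eta m$ edges. For close $G$,
\[
 \mu_{G,w}(A)\le(1+w)^{2\eta m}(1+\eta)^m\mu_{H_n,w_c}(A).
\]
So if $\eta$ is small enough, $\mu_{G,w}(|\mathbf A|/m\in I)\to0$ uniformly
over close $G$.

We have $\mu_{H_n,w}(B)\to0$. We claim that $\mu_{G,w}(B)\to1$ for some
close graphs $G$. Sample $A$ from $\mu_{H_n,(1-\eta)w}$, and form $G$ by
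adding each other edge of $H_n$ to $A$ independently with probability
$1-\eta$. Given $G$, the law of $A$ is $\mu_{G,w}$. With high probability
$G$ is close. Also $B$ holds with high probability, because
$(1-\eta)w<w_c$. This proves the claim.

Now pass from $H_n$ to such a $G$ by deleting one edge at a time. Each
deletion multiplies the probability of $B$ by at most $1+w$. Some close
graph $G_n$ therefore has $\frac1{2(1+w)}\le\mu_{G_n,w}(B)\le\frac12$. On
$G_n$, the density lies on each side of $I$ with probability bounded away
from zero, so $\Var|\mathbf A|=\Theta(m^2)$. After standardization, $I$
becomes an interval of length bounded below, inside a fixed bounded set,
with probability tending to zero. This rules out a Gaussian limit.
\end{proof}

\section{Exponential decay and analyticity}\label{sec:analytic}

\subsection{Exponential tails}

We need the two-function OSSS inequality for monotonic measures
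\cite{DRT}, in the form of \cite[Theorem~2.2]{Hut}. Let $B$ be an increasing
event, and let $B'$ be an event determined by a decision tree that queries
$e$ with probability $\delta_e$. Then
\[
 \Cov(\one_B,\one_{B'})\le\sum_e\delta_e\Cov(\one_B,\omega_e).
\]

\begin{proof}[Proof of Theorem~\ref{thm:analytic}, parts (1) and (2)]
Take $B=\{|C_v|\ge s\}$ and $B'=\{v\lra z\}$. Determine $B'$ by exploring
the cluster of $z$, so that $\delta_{xy}\le\tau(z,x)+\tau(z,y)$. Sum over
$z$. At every inverse temperature up to $\beta'$ this gives
\[
 (s-\chi)\mu_t(B)\le\Cov_t(\one_B,|C_v|)\le2\chi\frac d{dt}\mu_t(B).
\]
Let $t<t'$ correspond to $\beta<\beta'$. Integrating, we find
$\mu_t(B)\le\exp(-(t'-t)(s-\chi)/(2\chi))$. This proves (1), and (2) follows
from \eqref{eq:cov}.
\end{proof}

\subsection{Absence of zeros}

We bound ratios of partition functions by induction, as in Dobrushin's
approach to polymer models. The use of a local coupling to make the
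recursion contract is in the spirit of \cite{CFGZZ}. That work assumes a
coupling under all pinnings. Here only unoccupied edges may be pinned, so we
arrange the recursion to involve only subgraphs.

\begin{proof}[Proof of Theorem~\ref{thm:analytic}, part (3) and analyticity]
Fix $0<w\le e^\beta-1$. For $F\subseteq E$, write $Z_F$ and $\mu_F$ for the
partition function and measure of $(V,F)$. By monotonicity, part (1) holds
for each $\mu_F$.

We will choose $0<\delta\le\eps\le1$, depending only on $\Delta,M,\lambda$,
and prove the following by induction on $|F|$. The function
$Z_F(q,we^\zeta)/Z_F(q,w)$ has an analytic logarithm $L_F(\zeta)$ on
$|\zeta|\le\delta$, with $L_F(0)=0$ and
\begin{equation}\label{eq:ind}
 |L_F-L_{F-e}|\le\eps\qquad\text{for all }e\in F.
\end{equation}
For $F=\emptyset$ we have $L_F=0$.

Let $e=xy\in F$, and let $\Lambda$ be the set of vertices within distance
$R\ge1$ of $x$ in $G$. For $A\subseteq F$, let $D(A)$ be the union of the
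clusters of $A$ that meet $\Lambda$. Let $I(A)$ be the set of edges of $F$
with an endpoint in $D(A)$. Then $e\in I(A)$, so by induction we may define
\[
 g(A)=\zeta|A\cap I(A)|+L_{F\setminus I(A)}(\zeta)-L_{F-e}(\zeta).
\]
Let $A\sim\mu_F$ and $A'\sim\mu_{F-e}$. Given $A\cap I(A)$, the rest of $A$
has law $\mu_{F\setminus I(A)}$, and the same holds for $A'$. Hence
\begin{equation}\label{eq:two}
 \E e^{g(A)}=\frac{Z_F(q,we^\zeta)}{Z_F(q,w)}\,e^{-L_{F-e}(\zeta)},
 \qquad \E e^{g(A')}=1.
\end{equation}

Couple the configurations by taking $A'=A$ if $e\notin A$, and by using
Lemma~\ref{lem:couple} otherwise. Then $A'\subseteq A$, and they differ only
inside the cluster $C$ of $x$ in $A$. It follows that
$D(A')\subseteq D(A)\subseteq D(A')\cup C$. If $|C|\le R$, then
$C\subseteq\Lambda$ and so $D(A)=D(A')$. The induction hypothesis now gives
\[
 |g(A)-g(A')|\le\Delta|C|\big(\delta+\eps\one_{|C|>R}\big),\qquad
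 |g(A)|,\,|g(A')|\le2\eps\Delta|D(A)|.
\]
By \eqref{eq:two} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
 |\E e^{g(A)}-1|\le\Delta\,\big\|e^{2\eps\Delta|D(A)|}\big\|_{2}
 \Big(\delta\,\big\||C|\big\|_{2}+\eps\,\big\||C|\one_{|C|>R}\big\|_{2}\Big),
\end{equation}
with norms taken in $L^2(\mu_F)$.

We choose the constants in the order $R,\eps,\delta$. By part (1), we can
take $R$ so that $\Delta\||C|\one_{|C|>R}\|_2\le1/8$. Since
$|D(A)|\le\sum_{u\in\Lambda}|C_u|$ and $|\Lambda|\le\Delta^{R+1}$, the
inequalities of H\"older and Jensen give
\[
 \E e^{4\eps\Delta|D(A)|}\le M^{4\eps\Delta^{R+2}/\lambda}\le4
\]
for small enough $\eps$. Lastly take $\delta$ so that
$\Delta\delta\||C|\|_2\le\eps/8$. The right side of \eqref{eq:cs} is then at
most $\eps/2$. The principal logarithm of $\E e^{g(A)}$ is therefore
analytic in $\zeta$ and has modulus at most $\eps$. By \eqref{eq:two}, this
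completes the induction.

It remains to treat a neighborhood of $z=0$. The polynomial
$q^{-|V|}Z_G(q,z)$ is the partition function of the disordered polymer model
of \cite{HJP}, with no cutoff on polymer size. Its polymers are the
connected subgraphs $\Gamma$ with at least one edge, with weights
$q^{1-|V(\Gamma)|}z^{|E(\Gamma)|}$. Only $e^{O(j)}$ polymers with $j$ edges
contain a given vertex. So the Koteck\'y--Preiss condition \cite{KP} holds,
and $Z_G(q,z)\ne0$, on a disc about $0$ whose radius depends only on
$\Delta$. This disc and the points $we^\zeta$ form the neighborhood
$\mathcal U$.

Finally, \eqref{eq:ind} gives $|L_E|\le\Delta|V|$. Vitali's theorem then
shows that any limiting free energy is analytic on $(0,\beta)$, and
$\beta<\beta'$ was arbitrary.
\end{proof}

\subsection{Homogeneous graphs and sparse graphs}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
Take $K_0$ and $K_1$ from Corollary~\ref{cor:l2} at $\beta'$. Suppose $G$ is
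$\kappa$-homogeneous, and let $H$ be the host graph for $v$. By
monotonicity, a $\kappa$-fraction of the vertices of $H$ have expected
cluster size at least $\E_{\mu_G}|C_v|$. So $\E_{\mu_G}|C_v|\le K_1/\kappa$.

In an arbitrary $G$, at most $\kappa|V|$ vertices have
$\E|C_v|>K_1/\kappa$. Deleting them can only decrease the expected cluster
sizes of the others.

Now suppose $G$ is $(\eps_0,\kappa)$-sparse with $n$ vertices. Put
$p=w/(q+w)$ and $\ell=\Delta^{-1}\log(q-1)$. By \eqref{eq:bc},
\[
 p<\frac{w_c}{q+w_c}=\frac{\sinh\ell}{\sinh((\Delta-1)\ell)}<\frac1{\Delta-1}.
\]
Compare independent percolation with parameter $p$ to a branching process.
The cluster of $v$ has size $s$ with probability $O(e^{-c_1s})$, where
$c_1=c_1(q,\Delta)>0$.

Let $(S,A)$ be a connected subgraph containing $v$, and let $i$ be the
number of edges of $G$ that meet $S$. Adding an edge to a graph multiplies
its partition function by at least $1+w/q$. So
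$Z_G\ge q^{|S|}(1+w/q)^iZ_{G-S}$, and
\[
 \mu_G\big(C_v=(S,A)\big)=qw^{|A|}\frac{Z_{G-S}}{Z_G}
 \le q^{|A|-|S|+1}\,p^{|A|}(1-p)^{i-|A|}.
\]
The last two factors form the probability of the same event in independent
percolation. Set $\eps_0=c_1/(2\log q)$. For $s\le\kappa n$, sparseness
gives $\mu_G(|C_v|=s)=O(e^{-c_1s/2})$. By Corollary~\ref{cor:l2}, larger
clusters add at most $nq\,e^{-\kappa^2n/(4K_0)}=O(1)$ to $\E|C_v|$.
\end{proof}

\section{Algorithms}\label{sec:alg}

Choose $\beta'\in(\beta,\beta_c)$. By Theorem~\ref{thm:classes} and
monotonicity, Theorem~\ref{thm:analytic} applies with the same constants to
the $n$-vertex input graph and all its subgraphs. This is the only property
of the input that we use.

\begin{proof}[Proof of Theorem~\ref{thm:alg}, counting]
The polynomial $P(z)=q^{-n}Z_G(q,z)$ has degree $O(n)$, has $P(0)=1$, and
has no zeros in a fixed neighborhood of $[0,w]$. For such polynomials,
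Barvinok's interpolation method \cite[Section~2.2]{Barvinok} computes
$\log P(w)$ to within $\eps$ from the first $j=O(\log(n/\eps))$ Taylor
coefficients of $\log P$ at $0$.

As noted above, $P$ is a polymer partition function on a bounded-degree
graph. Its weights are explicit, and the power of $z$ in each weight is the
number of edges of the polymer. The first $j$ coefficients of $\log P$ can
therefore be computed in time $\mathrm{poly}(n)e^{O(j)}$ \cite{PR,HPR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}, sampling]
We generate one cluster at a time. Let $F$ be the subgraph induced by the
vertices not yet assigned to a cluster, and pick $v\in V(F)$. The cluster of
$v$ is $(S,A)$ with probability $qw^{|A|}Z_{F-S}/Z_F$. Given this cluster,
the remaining edges have law $\mu_{F-S}$.

By Theorem~\ref{thm:analytic}(1), restricting to $|S|=O(\log(n/\eps))$ loses
probability at most $\eps/(4n)$. There are $\mathrm{poly}(n/\eps)$ such
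candidates. List them, compute their probabilities to within a factor
$e^{\pm\eps/(8n)}$ with the FPTAS, normalize, and choose one. Each of the at
most $n$ steps has total variation error at most $\eps/n$.
\end{proof}

\end{document}
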